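# Quasi-isometric rigidity of the Grigorchuk groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_\omega$ be any of Grigorchuk's groups of intermediate growth. We prove that every quasi-isometry from a finitely generated group to $G_\omega$ is, on a subgroup of finite index, at bounded distance from a homomorphism. Thus $G_\omega$ is quasi-isometrically rigid, and its quasi-isometry group is its abstract commensurator. We also classify the groups $G_\omega$ up to quasi-isometry.

## 1. Introduction

Let $X=\{0,1\}$, $A=\{1,a\}\cong\mathbb Z/2$, $V=(\mathbb Z/2)^2$ and $\Gamma=A*V$. Let $\Omega$ be the set of sequences $\omega=(\omega_1,\omega_2,\dots)$ of surjective homomorphisms $V\to A$ that are not eventually constant.

Given $\omega\in\Omega$, let $\Gamma$ act on words over $X$ as follows. The element $a$ changes the first letter. An element $s\in V$ fixes the words without a $0$, and acts on $1^{i-1}0w$ by applying $\omega_i(s)$ to $w$. The resulting permutation group is the Grigorchuk group $G_\omega$. The first Grigorchuk group $\mathfrak G$, an infinite torsion group, arises when $\omega$ cycles through the three surjections.

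Gromov's programme asks which groups are quasi-isometric to a given group, and what its quasi-isometries are. We answer both questions for every $G_\omega$.

**Previous results.** Grigorchuk [G] proved that these groups have intermediate growth, with continuum many growth types and hence continuum many quasi-isometry classes. Erschler and Zheng [EZ] obtained much sharper growth estimates, including the growth exponent of $\mathfrak G$. Grigorchuk and de la Harpe [GH] showed that $\mathfrak G$ is a limit of groups that are virtually products of free groups; see also [BGH].

Röver [R] proved that the abstract commensurator $\operatorname{Comm}(\mathfrak G)$ is a finitely presented infinite simple group. Erschler [E] constructed groups that are commensurable with $\mathfrak G$ up to finite kernels but are not residually finite. So a rigidity theorem must allow finite kernels. To my knowledge, quasi-isometric rigidity was not known for any $G_\omega$.

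**Theorem A.** *Let $\omega\in\Omega$, let $\Lambda$ be a finitely generated group, and let $\Theta:\Lambda\to G_\omega$ be a quasi-isometry. There are a finite-index subgroup $\Lambda_0\le\Lambda$ and a homomorphism $\rho:\Lambda_0\to G_\omega$, with finite kernel and finite-index image, at bounded distance from $\Theta|_{\Lambda_0}$.*

For example, every finitely generated group quasi-isometric to $\mathfrak G$ is a torsion group.

**Corollary B.** *The natural map $\operatorname{Comm}(G_\omega)\to\operatorname{QI}(G_\omega)$ is an isomorphism. In particular, $\operatorname{QI}(\mathfrak G)$ is Röver's finitely presented infinite simple group.*

**Theorem C.** *For $\omega,\omega'\in\Omega$, the following are equivalent:*

1. *$G_\omega$ and $G_{\omega'}$ are quasi-isometric;*
2. *they have isomorphic finite-index subgroups;*
3. *there is $\tau\in\operatorname{Aut}(V)$ with $\omega_i'\circ\tau=\omega_i$ for all large $i$.*

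**Method.** We transfer the strategy that Dumoncel [D], building on Genevois and Tessera [GT], uses for permutational wreath products. That strategy has two steps. First, lift a coarse map to an approximation with fewer relations, whose tree-like geometry forces certain cosets to be preserved. Second, collapse these cosets and prove rigidity for the induced map.

Here the approximations are modelled on products of free groups, as in [GH]. The preserved cosets are those of the pointwise stabilisers of cylinders (§4). Collapsing them gives quasi-isometries of shifted Grigorchuk groups. We show that, at a sufficiently deep level, these are close to translations (§§5–6).

The differentiation argument in §5 is inspired by [EFW] and by the use of almost maximal stretch in [BJLPS]. The substitution $\sigma$ in §2 is a version of Lysenok's [L]. The graphs in §3 are in the spirit of Nekrashevych's limit spaces [N].

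Apart from standard facts, the proofs of Theorems A and C use only that each $G_\omega$ is infinite and amenable [G].

## 2. Algebraic preliminaries

Fix $\omega\in\Omega$. Let $G_n=\Gamma/N_n$ be the group defined by $(\omega_{n+1},\omega_{n+2},\dots)$, so that $G_0=G_\omega$. Groups act on words on the right. The *state* $g_v\in G_{n+|v|}$ of $g\in G_n$ is defined by $(vw)^g=v^gw^{g_v}$. It satisfies $(gh)_v=g_vh_{v^g}$. States embed the pointwise stabiliser $\operatorname{St}_{G_n}(m)$ of $X^m$ in $G_{n+m}^{X^m}$.

For $m\ge1$, the element $a\in G_n$ is an even permutation of $X^{m+1}$, while $s\in V$ is odd exactly when $\omega_{n+m}(s)=a$. Since $\omega$ is not eventually constant,
$$N_n\le\ker(\Gamma\to V).\tag{2.1}$$
In particular, $A$ and $V$ embed in $G_n$ and intersect trivially.

Let $\Gamma^+=V*aVa$, a subgroup of index two in $\Gamma$. Define $\Phi_n:\Gamma^+\to\Gamma\times\Gamma$, written $\gamma\mapsto(\gamma_0,\gamma_1)$, by
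$$s\mapsto(\omega_{n+1}(s),s),\qquad asa\mapsto(s,\omega_{n+1}(s)).$$
This lifts the state map, so $N_n=\Phi_n^{-1}(N_{n+1}\times N_{n+1})$. Iterating defines $\gamma_v\in N_{n+|v|}$ for $\gamma\in N_n$.

The following notation depends on an index $i\ge0$. Let $j\ge i+1$ be minimal with $\omega_{j+1}\ne\omega_j$, and put $q=2^{j-i+1}$. Let $z$ generate $\ker\omega_{i+1}$ and let $t$ generate $\ker\omega_{j+1}$, so that $V=\langle z,t\rangle$. Put $D=\langle a,t\rangle$ and $D^+=\langle ata,t\rangle$. Define endomorphisms of $\Gamma$ by
$$\sigma:\ a\mapsto ata,\ t\mapsto t,\ z\mapsto z;\qquad\theta:\ a\mapsto t,\ t\mapsto a,\ z\mapsto1.$$
Then $\theta^2$ is a retraction onto $D$, and $\theta^3=\theta$.

Checking on generators gives $\Phi_i(\sigma\gamma)=(\theta\gamma,\gamma)$. It also shows that every pair $(\gamma_0,\gamma_1)$ in the image of $\Phi_i$ satisfies $\theta\gamma_0=\theta^2\gamma_1$. Conversely, every such pair is the image of
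$$a\,\sigma\big(\gamma_0\,\theta(\gamma_1)^{-1}\big)\,a\;\sigma(\gamma_1).\tag{2.2}$$

**Lemma 2.1.** *For $i\le l\le j$, we have $\theta^2(N_l)\le\langle(at)^{2^{j-l+2}}\rangle\le N_l$.*

*Proof.* We have $\Phi_j((at)^2)=(t,t)$, and $\Phi_l((at)^2)=(ta,at)$ for $i\le l<j$. This gives the second inclusion.

We prove the first by downward induction. Let $\gamma\in N_j$. The images of $\gamma_1$ and $\gamma_0$ in $V$ are the two coordinates of $\gamma$ in the abelianisation of $\Gamma^+$. They vanish by (2.1). Hence $\theta^2\gamma\in[D^+,D^+]=\langle(at)^4\rangle$.

For $i\le l<j$, the second coordinate of $\Phi_l$ commutes with $\theta^2$. It is injective on $D^+=\theta^2(\Gamma^+)$ and sends $(at)^2$ to $at$. This gives the inductive step. ∎

In particular, $\theta(N_{i+1})\le\langle(at)^q\rangle\le N_{i+1}$, and hence $\sigma(N_{i+1})\le N_i$. So $\sigma$ induces a homomorphism $G_{i+1}\to G_i$, and $\theta$ induces an endomorphism of $G_{i+1}$ whose image has order at most $2q$. Therefore
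$$\operatorname{St}_{G_i}(1)=\{(g_0,g_1):\theta g_0=\theta^2g_1\}\quad\text{has index at most }2q\text{ in }G_{i+1}^2.\tag{2.3}$$
By induction, $\operatorname{St}_{G_i}(m)$ has finite index in $G_{i+m}^{X^m}$. For word length with respect to $A\cup V$, formula (2.2) gives
$$\|g\|\le3\|g_0\|+6\|g_1\|+2\qquad(g\in\operatorname{St}_{G_i}(1)).\tag{2.4}$$

Call $n\ge1$ *good* if $\omega_n,\omega_{n+1},\omega_{n+2}$ are not all equal. There are infinitely many good $n$. Let $|\gamma|$ be the number of letters $a$ in the reduced word for $\gamma\in\Gamma$. Let $N_i[r]$ be the normal closure in $\Gamma$ of $\{\gamma\in N_i:|\gamma|\le r\}$.

**Lemma 2.2.** *The image of the map $N_0\to N_n^{X^n}$, $\gamma\mapsto(\gamma_v)_v$, contains $[N_n,N_n]^{X^n}$. If $n$ is good, its kernel is contained in $N_0[2^{n+4}]$.*

*Proof.* Let $u\in[N_{i+1},N_{i+1}]$. Since $\theta(N_{i+1})$ is cyclic, $\theta u=1$. Thus the elements $\sigma(u)$ and $a\sigma(u)a$ of $[N_i,N_i]$ map to $(1,u)$ and $(u,1)$. The first assertion follows by induction.

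Next we show that $\ker\Phi_i$ is normally generated in $\Gamma$ by the commutators $[z,yzy^{-1}]$ with $y\in D\setminus D^+$. Let
$$Z=\langle yzy^{-1}:y\in D^+\rangle\le\sigma(\ker\theta).$$
Then $\Phi_i$ sends $Z$ and $aZa$ into different factors, so these commutators lie in the kernel. Modulo them, $Z$ and $aZa$ commute, and both are normalised by $D^+=\sigma(D)$. Every element of $\Gamma^+$ is therefore congruent to some
$$\sigma(u)\cdot a\sigma(u')a\cdot\sigma(y),\qquad u,u'\in\ker\theta,\quad y\in D.$$
Its image is $(u'\theta(y),uy)$. If this is trivial, applying $\theta^2$ gives $y=1$, and then $u=u'=1$. This proves the description of the kernel.

By Lemma 2.1, $(at)^{2q}\in N_i$. Modulo this relation we may take $|y|\le q$ in the commutators above. Hence $\ker\Phi_i\le N_i[4q]$.

Now suppose that $\gamma\in N_i$ has $\gamma_0,\gamma_1\in N_{i+1}[r]$, where $r\ge2q$. Then $\theta\gamma_1\in\langle(at)^q\rangle\le N_{i+1}[r]$. Since $|\sigma u|\le2|u|$, the element (2.2) lies in $N_i[2r]$. It differs from $\gamma$ by an element of $\ker\Phi_i$, so $\gamma\in N_i[2r]$.

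If $n$ is good and $i<n$, then $j\le n+1$, so $2q\le2^{n-i+3}$. Apply the preceding paragraph with $r=2^{n-i+3}$, for $i=n-1,\dots,0$. ∎

## 3. A tower of graphs

Let $Y_n$ be the graph with vertex set $G_n/A\sqcup G_n/V$ and edge set $G_n$, where the edge $g$ has length one and joins $gA$ to $gV$. The $A$-vertices have degree two and the $V$-vertices have degree four. The group $G_n$ acts on the left, simply transitively on edges. The distance between edge midpoints is the word distance.

The universal cover of $Y_n$ is the Bass–Serre tree $T$ of $\Gamma$. The deck group is $N_n$, which is free.

For $\alpha\in X$, define $p_\alpha:Y_n\to Y_{n+1}$ by mapping the edge $g$ affinely onto half of the edge $g_\alpha$, as follows:

- $gA$ goes to the midpoint of $g_\alpha$;
- $gV$ goes to $g_\alpha V$ if $\alpha^g=1$, and to $g_\alpha A$ if $\alpha^g=0$.

This is well defined. Indeed, $(ga)_\alpha=g_\alpha$, and $(gs)_\alpha$ equals $g_\alpha s$ or $g_\alpha\omega_{n+1}(s)$ in the two respective cases.

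For words, put $p_{vw}=p_w\circ p_v$. Then $p_v$ maps each edge affinely onto one of the $2^{|v|}$ equal subintervals of an edge, and
$$p_v(gx)=g_v\,p_{v^g}(x).\tag{3.1}$$
The same formulas define a lift $\tilde p_v:T\to T$ with $\tilde p_v(\gamma x)=\gamma_v\tilde p_v(x)$ for $\gamma\in N_n$.

Define
$$H_v=\{g:v^g=v,\ g_v=1\},\qquad d_v(x,y)=2^{|v|}\,d(p_vx,p_vy).$$
Note that $d\ge d_v\ge d_{vw}$, and that $d_v=d$ on each closed edge. A *section* of $p_v$ means a $2^{|v|}$-Lipschitz right inverse.

**Lemma 3.1.**

1. *The fibres of $p_v$ are the $H_v$-orbits.*
2. *Every point lies in the image of a section of $p_v$.*
3. *Let $m=\max_{\alpha\in X}d(p_\alpha x,p_\alpha y)$. Then $d(x,y)\le c_0(m+1)$ for an absolute constant $c_0$. If $m<1/2$, then $d(x,y)\le2m$.*

*Proof.* (1) Edges $g,g'$ have the same image under $p_\alpha$ exactly when $g'g^{-1}\in H_\alpha$. The edges at a vertex map onto all the half-edges at its image, so the claim also holds for vertices. For longer words, use induction: taking the state at $\alpha$ maps $H_{\alpha w}$ onto $H_w$ with kernel $H_\alpha$. Surjectivity follows by using $\sigma$ or its conjugate by $a$.

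(2) Map the edge $1$ of $Y_{n+1}$ onto the path of length two from $V$ to $aV$ in $Y_n$, with $V\mapsto V$ and $A\mapsto aV$. This extends $\sigma$-equivariantly to a section $\iota$ of $p_1$, and $a\iota$ is a section of $p_0$. Compose such sections, and translate by $H_v$.

(3) The first inequality follows from (2.4). For the second, note that $Y_n$ is the union of the segments $E_g=[gV,gaV]$ with $g\in\operatorname{St}_{G_n}(1)$. The map $p_\alpha$ sends $E_g$ affinely onto the edge $g_\alpha$. Under $(p_0,p_1)$, the endpoints of $E_g$ go to $(g_0A,g_1V)$ and $(g_0V,g_1A)$. By (2.3), $\operatorname{St}_{G_n}(1)\cap(A\times V)$ is the subgroup $V$ of $G_n$. Hence $(p_0,p_1)$ is injective on $V$-vertices.

If $x$ and $y$ lie in one $E_g$, the claim is clear. Otherwise they lie in segments that map to different edges under some $p_\alpha$. The nearest endpoints $\bar x,\bar y$ of these segments then satisfy $d(x,\bar x)+d(y,\bar y)\le2m$. For both letters $\alpha$, the vertices $p_\alpha\bar x$ and $p_\alpha\bar y$ are at distance at most $2m<1$, so they coincide. Thus $\bar x=\bar y$. ∎

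By (2.3), (3.1) and the Švarc–Milnor lemma,
$$P_n=(p_v)_{v\in X^n}:Y_0\to Y_n^{X^n}\quad\text{is a }\operatorname{St}_{G_0}(n)\text{-equivariant quasi-isometry.}\tag{3.2}$$

**Lemma 3.2.** *The graph $Y_n$ has girth $8$, and every $V$-vertex lies on two $8$-cycles with no common edge. If $\omega_{n+1}\ne\omega_{n+2}$, then $\operatorname{Aut}(Y_n)=G_n$.*

*Proof.* Label the turn between edges $g$ and $gs$ at a $V$-vertex by $s\in V\setminus\{1\}$. Cyclically reduced closed paths of length $2m$ correspond to relations $as_1\cdots as_m=1$. Here $m$ must be even, and the two states are
$$s_1\,\omega_{n+1}(s_2)\,s_3\cdots\omega_{n+1}(s_m),\qquad\omega_{n+1}(s_1)\,s_2\,\omega_{n+1}(s_3)\cdots s_m.$$
Let $z$ and $z'$ generate $\ker\omega_{n+1}$ and $\ker\omega_{n+2}$.

For $m=2$ the states are nontrivial. For $m=4$, the case $m=2$ in $G_{n+1}$ shows that they are trivial exactly when all $s_i=z$. This proves the first sentence.

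Suppose $z\ne z'$. For $m=8$ with no $s_i$ equal to $z$, the case $m=4$ in $G_{n+1}$ shows that the states are trivial exactly when all $s_i=z'$. An automorphism therefore preserves the label $z$, then the label $z'$, and hence all labels. On edges it commutes with right multiplication by $A$ and $V$, so it is a left translation. ∎

Fix $w\in X^j$. Let $I$ be a closed interval in the interior of an edge of $Y_{n+j}$, made of $\ell\ge1$ of its $2^j$ equal subintervals. A component of $p_w^{-1}(I)\subset Y_n$ is called a *slab of width $\ell$*. The next lemma is needed only when $\omega$ has arbitrarily long constant blocks.

**Lemma 3.3.** *If $\omega_{n+1}=\dots=\omega_{n+j}$, a slab of width $\ell$ has between $\ell2^{\ell/2}$ and $2\ell2^{\ell/2}$ edges.*

*Proof.* Use a section to lift $I$ to a path $J$ in the slab. By Lemma 3.1(1), the slab is $HJ$, where $H$ is generated by the $H_w$-stabilisers of the vertices of $J$. It has $\ell|H|$ edges.

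The stabilisers of $A$-vertices are trivial. Let $z$ generate $\ker\omega_{n+1}$; it is supported on the words beginning with $1^j$. A $V$-vertex $gV$ of $J$ does not map to a vertex, so $w^g\ne1^j$. Its stabiliser is therefore
$$g(V\cap H_{w^g})g^{-1}=\langle gzg^{-1}\rangle,$$
which is supported on the words beginning with $(1^j)^{g^{-1}}$. Since $J$ maps injectively, it has no turn labelled $z$.

Both elements $t\in V\setminus\langle z\rangle$ act in the same way on $X^j$. The identity $(at)^2=(ta,at)$ shows inductively that $at$ acts there as a $2^j$-cycle. Also, $V$ fixes $1^j$. If $gV$ and $g'V$ are $2r$ steps apart along $J$, with $r>0$, then $r<2^j$. So $(at)^r$, and hence $g^{-1}g'$, moves $1^j$.

Thus the stabilisers have disjoint supports. It follows that $|H|=2^\nu$, where $\nu\in[\ell/2,\ell/2+1]$ is the number of $V$-vertices of $J$. ∎

## 4. Quasi-isometries respect the tower

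For $L\ge1$, an *$L$-quasi-isometry* between graphs will mean an $L$-Lipschitz map $\phi$ with an $L$-Lipschitz quasi-inverse $\psi$, such that $\phi\psi$ and $\psi\phi$ move points by at most $L$. Every quasi-isometry is at bounded distance from such a map, with $L$ and the distance controlled by its constants.

Fix $L$, and fix an integer $k$ with $2^k>32L$. Primes refer to a second sequence $\omega'\in\Omega$.

**Proposition 4.1.** *Let $\phi:Y_0\to Y_0'$ be an $L$-quasi-isometry, let $n$ be good for $\omega$, and let $w\in X^{n+k}$. There is $v\in X^n$ such that $p_w\phi$ maps every fibre of $p_v$ to a set of diameter at most $36L^2$.*

*Proof.* Put $f=p_w\phi$. Its Lipschitz constant is at most $L2^{-n-k}<2^{-n-5}$. Choose a lift $\tilde f:T\to T$, with induced homomorphism $f_*:N_0\to N'_{n+k}$.

*Step 1. For every $\tilde x\in T$, there are $\gamma,\gamma'\in N_0$ moving $\tilde x$ by at most $12L2^{n+k}$ such that $f_*\gamma$ and $f_*\gamma'$ do not commute.*

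Let $x\in Y_0$ be the image of $\tilde x$. By Lemma 3.2, there are two loops at $f(x)$, of length at most $10$, that do not commute in the fundamental group. Apply a section of $p_w$ through $\phi(x)$, then apply $\psi$. Join the resulting loops to $x$ by a common path of length at most $L$. This gives loops of the required length.

The map $f\psi$ is at distance less than one from $p_w$, so the two maps are homotopic. Hence the images of our loops under $f$ do not commute.

*Step 2. For some $v\in X^n$, the element $f_*\gamma$ depends only on $\gamma_v$.*

The group $N_0[2^{n+4}]$ is generated by elements that move some point of $T$ by at most $2^{n+5}$. Their images under $f_*$ move a point by less than one, so they are trivial. By Lemma 2.2, $f_*$ factors through a subgroup $E$ with
$$[N_n,N_n]^{X^n}\le E\le N_n^{X^n}.$$

By Step 1, $f_*(N_0)$ is a nonabelian free group. So, for some $v$, the $v$-th copy of $[N_n,N_n]$ has nontrivial image. This image is normal in $f_*(N_0)$ and therefore has trivial centraliser there. Elements of $E$ with trivial $v$-coordinate commute with that copy, so they are killed.

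*Step 3. The bound on fibres.*

Suppose $p_vx=p_vy$. Since $p_v$ has a section, it is surjective on fundamental groups. We can therefore choose lifts with $\tilde p_v\tilde x=\tilde p_v\tilde y$. Take $\gamma,\gamma'$ from Step 1 at $\tilde x$.

The element $\gamma_v$ moves $\tilde p_v\tilde y$ by at most $12L2^k$. Apply a section through $y$ to the corresponding loop. This gives $\delta\in N_0$ with $\delta_v=\gamma_v$ that moves $\tilde y$ by at most $12L2^{n+k}$. By Step 2, $f_*\gamma=f_*\delta$. So this element moves both $\tilde f\tilde x$ and $\tilde f\tilde y$ by at most $R=12L^2$. The same holds for $f_*\gamma'$.

Both points are within $R/2$ of the axes of both elements. If their distance exceeded $3R$, the axes would share a segment longer than the sum of the translation lengths. A commutator of the two elements would then fix a point, and hence be trivial. This contradicts Step 1. ∎

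### The boundary map

Say that a Lipschitz map $f$ on $Y_0$ *depends only on $v$* if it maps the fibres of $p_v$ to uniformly bounded sets. It then depends only on each prefix of $v$. Using sections, we also see that $d(fx,fy)$ is bounded in terms of $d(p_vx,p_vy)$.

If $f$ depends only on $v$, and also only on a different word $v'$ of the same length $n$, then $f$ is bounded. Indeed, $\operatorname{St}_{G_0}(n)$ contains $K^{X^n}$ for some finite-index $K\le G_n$. This subgroup acts coboundedly and is contained in $H_vH_{v'}$. On the other hand, $p_w\phi$ is never bounded.

Proposition 4.1 therefore assigns to each $\eta\in X^{\mathbb N}$ a unique sequence $\eta^\phi\in X^{\mathbb N}$ with the following property:

> For every prefix $v$ of $\eta^\phi$, the map $p_w\phi$ depends only on $v$ for all sufficiently long prefixes $w$ of $\eta$.

Moreover,
$$\text{for good }n,\text{ the first }n+k\text{ letters of }\eta\text{ determine the first }n\text{ letters of }\eta^\phi.\tag{4.1}$$

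The defining property shows that $\eta^\phi$ is unchanged by bounded perturbations of $\phi$, and that $\eta^{\phi\chi}=(\eta^\phi)^\chi$. So $\eta\mapsto\eta^\phi$ is a homeomorphism, which we call the *boundary map*. By (3.1), for a left translation it is the usual action on $X^{\mathbb N}$.

Let $\mathcal F_n$ be the set of $L$-quasi-isometries $Y_0\to Y_0$ whose boundary maps preserve every cylinder $vX^{\mathbb N}$ with $v\in X^n$. These sets decrease with $n$, and $\phi\in\mathcal F_n$ implies $\psi\in\mathcal F_n$.

**Corollary 4.2.** *There is $C=C(L)$ such that, for good $n$, $\phi\in\mathcal F_n$ and $v\in X^n$,*
$$d(p_v\phi x,p_v\phi y)\le L\,d(p_vx,p_vy)+C.$$
*For any section $\iota$ of $p_v$, the maps $\phi_v=p_v\phi\iota$ and $\psi_v=p_v\psi\iota$ are $L$-Lipschitz. The map $\phi_vp_v$ is within $C$ of $p_v\phi$. Both $\phi_v\psi_v$ and $\psi_v\phi_v$ are within $C+L$ of the identity.*

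*Proof.* For every $w\in vX^k$, the word given by Proposition 4.1 must be $v$. Applying Lemma 3.1(3) $k$ times proves the inequality when $p_vx=p_vy$. The general case follows by using a section through $x$. The other assertions follow from the inequality for $\phi$ and for $\psi$. ∎

In particular, the number of edge midpoints that $\phi_v$ sends into any one edge is bounded in terms of $L$.

## 5. There is no asymptotic stretch

Define
$$\lambda_n=\sup\{d(p_v\phi x,p_v\phi y):\phi\in\mathcal F_n,\ v\in X^n,\ d(x,y)\le2^n\}\le L.$$
Cutting a geodesic in half shows that $\lambda_{n+1}\le\lambda_n$. Put $\lambda=\lim\lambda_n$.

**Proposition 5.1.** *We have $\lambda\le1$.*

The first step turns almost maximal stretch along one path into a contraction estimate for the inverse on a whole ball.

**Lemma 5.2.** *Suppose $\lambda>1$. There is $C_1=C_1(L)$ with the following property. For every $j\ge3$ and every sufficiently large good $n$, there are $\psi\in\mathcal F_{n+j}$, $w\in X^{n+j}$ and a ball $B\subset Y_0$ of radius $2^{n+j-3}/L$ such that $p_w\psi(B)$ lies in the middle half of an edge and*
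$$d_w(\psi x,\psi y)\le\lambda^{-1}d_w(x,y)+C_12^n\qquad(x,y\in B).$$

*Proof.* Choose $\epsilon>0$ with $3\epsilon\,2^j4^{2^j}<1$. Let $n$ be good, with $\lambda_n\le\lambda+\epsilon$ and $2^n\ge L$. Fix a good $m\ge n+j$, and let $m'\ge m$ be large. Choose $\phi\in\mathcal F_{m'}$, $u\in X^{m'}$ and points $x_0,x_1$ with
$$d(x_0,x_1)\le2^{m'},\qquad d_u(\phi x_0,\phi x_1)\ge(\lambda-\epsilon)2^{m'}.$$
Let $v$ and $w=vw'$ be the prefixes of $u$ of lengths $n$ and $n+j$. The function $F(x)=2^{-n}d_u(\phi x_0,\phi x)$ has three properties:

- (i) $|F(x)-F(y)|\le\lambda+\epsilon$ whenever $d(x,y)\le2^n$.
- (ii) $|F(x)-F(y)|\le L\,d(p_vx,p_vy)+C$.
- (iii) $F$ varies by at most $C2^{m-n}$ on each $H_w$-orbit.

Property (i) follows from the definition of $\lambda_n$. Properties (ii) and (iii) follow from Corollary 4.2 at levels $n$ and $m$.

*Averaging over fibres.* The amenable group $H_w$ has a right-invariant mean $\mathbb E$. By (iii) and Lemma 3.1(1), the formula
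$$\bar F(p_wx)=\mathbb E_{g\in H_w}F(gx)$$
defines a function on $Y_{n+j}$. By (i) and Lemma 3.1(2), it changes by at most $\lambda+\epsilon$ over distances at most $2^{-j}$. By (iii),
$$\bar F(p_wx_1)-\bar F(p_wx_0)\ge(\lambda-\epsilon)2^{m'-n}-2C2^{m-n}.$$

A geodesic from $p_wx_0$ to $p_wx_1$ consists of at most $2^{m'-n-j}$ full edges and at most two partial edges. If $m'$ is large enough, $\bar F$ therefore increases by at least $(\lambda-2\epsilon)2^j$ along some oriented edge $e$. Along each of the $2^j$ subintervals of $e$, it then increases by at least
$$\lambda+\epsilon-3\epsilon2^j.\tag{5.1}$$

*Finding a ball on which $F$ is almost affine.* Parametrise $e$ by $[0,2^j]$, and let $\beta$ be the induced function on $p_{w'}^{-1}(e)\subset Y_n$. It changes by $\pm1$ along each edge. Choose a vertex $o$ with $\beta(o)=2^{j-1}$. The closed ball $Q=B(o,2^{j-2})$ is a subgraph with at most $4^{2^j}$ edges, and it projects into the middle half of $e$.

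Fix a section $\iota$ of $p_v$. For an edge $[y,y']$ of $Q$ with $\beta(y')=\beta(y)+1$, and for $g\in H_w$, consider the deficit
$$\lambda+\epsilon-\big(F(g\iota y')-F(g\iota y)\big).$$
It is nonnegative by (i), and its mean is at most $3\epsilon2^j$ by (5.1). So, for some $g$, the sum of the deficits over all edges of $Q$ is less than one. Summing along geodesics from $o$ gives a constant $c$ such that
$$|F(g\iota y)-\lambda\beta(y)-c|\le2\quad\text{for every vertex }y\in Q.$$

Put $x_*=g\iota(o)$ and $B_*=B(x_*,2^{n+j-2})$. If $x\in B_*$, then $p_vx\in g_vQ$. So $p_vx$ is within one of $g_vy=p_v(g\iota y)$ for some vertex $y\in Q$. The element $g_v\in H_{w'}$ preserves $\beta$. Thus (ii) gives
$$|F(x)-\lambda\beta(p_vx)-c|\le C_0:=C+2L+2.$$
For $x,y\in B_*$, it follows that
$$\lambda\,d_w(x,y)=\lambda2^n|\beta(p_vx)-\beta(p_vy)|\le d_w(\phi x,\phi y)+2C_02^n.$$

Finally, let $\psi$ be the quasi-inverse of $\phi$, and put $B=B(\phi x_*,2^{n+j-3}/L)$. Then $\psi(B)\subset B_*$. Applying the last inequality to points of $\psi(B)$ proves the lemma with $C_1=2C_0+2L$. ∎

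*Proof of Proposition 5.1.* Suppose $\lambda>1$, and consider data from Lemma 5.2. For a good $n'\in[n,n+j]$, write $w=vw'$ with $|v|=n'$. Let $f=\psi_v:Y_{n'}\to Y_{n'}$ be defined using a section through the centre of $B$, and let $o$ be the projection of that centre. Then
$$d_{w'}(fx,fy)\le\lambda^{-1}d_{w'}(x,y)+C_12^{n-n'}\quad\text{on }B(o,2^{n+j-n'-3}/L).\tag{5.2}$$
We obtain a contradiction by counting, in two cases.

*Case 1: the constant blocks of $\omega$ have bounded length.*

Choose $\kappa\in(1/\lambda,1)$. Good levels occur with bounded gaps. So, for large $j$, we can choose $n'$ such that $n'-n$ is bounded independently of $j$ and
$$2C_12^{n-n'}\le\frac{\kappa-1/\lambda}{2L}.$$

Consider a geodesic segment of length $1/(2L)$ in the ball of (5.2). Its image under $f$ has length at most $1/2$, so it meets at most one vertex. If it meets one, cut the segment at a preimage of that vertex. The endpoints of each piece then map into a common closed edge, where $d_{w'}=d$. By (5.2), the endpoints of the whole segment have images at distance at most $\kappa/(2L)$. Subdividing geodesics from $o$ gives
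$$d(fo,fx)\le\kappa\,d(o,x)+1$$
throughout the ball.

Let $b_l(R)$ be the number of elements of $G_l$ of length at most $R$. Since $f$ has bounded multiplicity, there is $M=M(L)$ with
$$b_{n'}(R)\le M\,b_{n'}(\kappa R+M)\qquad(R\le R_j),$$
where $R_j\to\infty$ as $j\to\infty$. Iteration gives
$$b_{n'}(R)\le M'R^{M'}\qquad(1\le R\le R_j),\tag{5.3}$$
with $M'$ independent of $j$.

On the other hand, fix $h\ge1$. The numbers $q$ in (2.3) are bounded in the present case. So the index of $\operatorname{St}_{G_l}(h)$ in $G_{l+h}^{X^h}$ is bounded independently of $l$. Since $G_{l+h}$ is infinite, at least $R^{2^h}$ tuples have all entries of length at most $R$. A fixed proportion of them lie in one coset of $\operatorname{St}_{G_l}(h)$.

Translating these tuples into the subgroup and applying (2.4) repeatedly gives $b_l(R)\ge c_hR^{2^h}$, with $c_h>0$ independent of $l$. For $2^h>M'$ and large $j$, this contradicts (5.3).

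*Case 2: $\omega$ has arbitrarily long constant blocks.*

For every $j$, there are arbitrarily large good $n$ with $\omega_{n+1}=\dots=\omega_{n+j}$: take the index just before a long maximal block. Choose such an $n$, and put $n'=n$.

Given $\ell$, take $j$ large. Using a section of $p_{w'}$ through $o$, we find a slab $S$ of width $\ell$ at distance at most one from $o$. By Lemma 3.3, its diameter is bounded in terms of $\ell$. So it lies in the ball of (5.2).

The set $f(S)$ is connected and projects into the middle half of an edge. By (5.2), it lies in a slab of width at most $\ell/\lambda+C_1+2$. Lemma 3.3 and bounded multiplicity now give
$$\ell\,2^{\ell/2}\le M(\ell+M)\,2^{\ell/(2\lambda)},$$
with $M$ independent of $\ell$. This is false for large $\ell$. ∎

## 6. Rigidity

Call a map *$\epsilon$-short* if $d(fx,fy)\le(1+\epsilon)d(x,y)+\epsilon$ for all $x,y$.

**Lemma 6.1.** *For all $R,\delta>0$, there is $\epsilon>0$, independent of $n$, with the following property. If an $\epsilon$-short map $f:Y_n\to Y_n$ moves every point by at most $R$, then it moves every point by at most $\delta$.*

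*Proof.* First suppose that $f$ moves every point by less than $1/4$. Let $O$ be an $8$-cycle with successive vertices $y_i$, $i\in\mathbb Z/8$. Let $\tau_i$ be the signed displacement of $y_i$ along $O$, with $\tau_i=0$ if $fy_i\notin O$. Since the girth is $8$,
$$d(fy_i,fy_{i+1})=d(fy_i,O)+1+\tau_{i+1}-\tau_i+d(fy_{i+1},O).$$
Each left side is at most $1+2\epsilon$. Summing gives $d(fy_i,O)\le8\epsilon$ for all $i$.

At a $V$-vertex $c$, apply this to a cycle through $c$ that does not contain the edge along which $c$ is moved. We get $d(fc,c)\le8\epsilon$.

Any point $x$ lies between two $V$-vertices $c,c'$ at distance two. Shortness gives $d(fx,c)\le d(x,c)+11\epsilon$, and likewise for $c'$. The point $x$ lies on the geodesic from $fx$ to one of $c,c'$. Hence $d(fx,x)\le11\epsilon$.

In general, choose $j$ with $2^{-j}R<1/4$. For $w\in X^j$ and a section $\iota$ of $p_w$ through $x$, the preceding argument applies to $p_wf\iota$. It gives $d(p_wfx,p_wx)\le11\epsilon$. If $11\cdot2^j\epsilon<\min(\delta,1/2)$, then $j$ applications of Lemma 3.1(3) give $d(fx,x)\le\delta$. ∎

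In particular,
$$\text{every nontrivial element of }G_n\text{ has unbounded displacement on }Y_n.\tag{6.1}$$

**Proposition 6.2.** *For every $L$, there is a good $n$ with the following property. For each $\phi\in\mathcal F_n$ and $v\in X^n$, there is $g\in G_n$ such that $d(p_v\phi x,g\,p_vx)\le C+3$ for all $x\in Y_0$.*

*Proof.* Put $\delta=1/100$. Choose $\epsilon\le\delta$ so that Lemma 6.1, with $R=C+L$, applies to $3\epsilon$-short maps. By Proposition 5.1, there is $l$ with $\lambda_l\le1+\epsilon$. Choose $n\ge l$ such that
$$(1+\epsilon)2^{l-n}\le\epsilon,\qquad\omega_{n+1}\ne\omega_{n+2}.$$

For $\phi\in\mathcal F_n$ and $v\in X^n$, cutting a geodesic into pieces of length at most $2^l$ gives
$$d_v(\phi x,\phi y)\le(1+\epsilon)\big(d(x,y)+2^l\big).$$
Thus $f=\phi_v$ is $\epsilon$-short, and so is $f'=\psi_v$. By Corollary 4.2 and Lemma 6.1, both $ff'$ and $f'f$ move points by at most $\delta$. Consequently
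$$|d(fx,fy)-d(x,y)|\le6\delta\quad\text{whenever }d(x,y)\le2,$$
and similarly for $f'$.

Let $c$ be a $V$-vertex, and take three of its neighbours. Their images lie in an isometrically embedded tree around $fc$. They are at distance $1\pm6\delta$ from $fc$ and at distance $2\pm6\delta$ from each other. Their median is therefore a branch point within $9\delta$ of $fc$. Call this $V$-vertex $\bar f(c)$.

Define $\bar f'$ in the same way. Distances between $V$-vertices are even integers. The estimates above thus show that $\bar f$ and $\bar f'$ are mutually inverse and preserve pairs at distance two. So $\bar f$ extends to an automorphism of $Y_n$ within distance $3$ of $f$. By Lemma 3.2, this automorphism is an element of $G_n$. Corollary 4.2 completes the proof. ∎

### Proof of Theorem A

Identify $G_0$ with the set of edge midpoints of $Y_0$, and regard $\Theta$ as a map to $Y_0$. Conjugating left translations of $\Lambda$ by $\Theta$ gives $L$-quasi-isometries $\phi_g$ of $Y_0$, with one $L$ for all $g\in\Lambda$. Uniformly in all variables, $\phi_g\Theta(x)$ is at bounded distance from $\Theta(gx)$, and $\phi_{gh}$ is at bounded distance from $\phi_g\phi_h$.

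The boundary maps define a right action of $\Lambda$ on $X^{\mathbb N}$. Let $n$ be given by Proposition 6.2. By (4.1), every translate of a cylinder of length $n$ is a union of cylinders of length $n+k$. There are only finitely many such unions. Hence
$$\Lambda_1=\{g:\phi_g\in\mathcal F_n\}$$
is a subgroup of finite index.

For $g\in\Lambda_1$, Proposition 6.2 gives $\rho(g)\in G_n^{X^n}$ such that $P_n\phi_g$ and $\rho(g)P_n$ are at uniformly bounded distance. By (6.1), no other element has this property, even with a larger bound. It follows that $\rho$ is a homomorphism.

Furthermore, $\rho(g)P_n\Theta(1)$ is at uniformly bounded distance from $P_n\Theta(g)$. By (3.2), $\rho:\Lambda_1\to G_n^{X^n}$ is a quasi-isometry. So it has finite kernel and finite-index image.

Let $\Lambda_0$ be the preimage under $\rho$ of $\operatorname{St}_{G_0}(n)$. Then $\rho|_{\Lambda_0}$ takes values in $G_0$. By (3.2) again, it is at bounded distance from $\Theta|_{\Lambda_0}$. ∎

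### Proof of Corollary B

Apply Theorem A with $\Lambda=G_\omega$. For each $g\in\Lambda_0$, the maps $\Theta\circ g$ and $\rho(g)\circ\Theta$ are at bounded distance. By (6.1), $\rho$ is therefore injective, so it is a commensuration. This proves surjectivity.

If a commensuration $\rho$ is at bounded distance from the identity, then $g^{-1}\rho(g)$ has bounded displacement for every $g$ in its domain. By (6.1), $\rho(g)=g$. This proves injectivity. The statement about $\mathfrak G$ follows from Röver's theorem quoted in §1. ∎

## 7. Proof of Theorem C

If (3) holds, then $G_n=G_n'$ for large $n$. Both $G_\omega$ and $G_{\omega'}$ are commensurable with $G_n^{X^n}$, so (2) holds. Clearly (2) implies (1).

Assume (1). By Theorem A and the composition rule for boundary maps, there is a homeomorphism $h$ of $X^{\mathbb N}$ conjugating a finite-index subgroup $K\le G_\omega$ to a finite-index subgroup $K'\le G_{\omega'}$. We recover the tail of $\omega$ from measures and germs.

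**Measures.** Let $\mu$ be the uniform Bernoulli measure. The group $G_\omega$ is transitive on each $X^n$, by induction using $a$ and $\sigma$. So its closure in the compact group of tree automorphisms is transitive on $X^{\mathbb N}$. The closure of $K$ therefore has finitely many orbits $U_1,\dots,U_r$, all clopen. These are the minimal sets of $K$, and each carries a unique $K$-invariant probability measure. The same statements hold for $K'$.

It follows that $h$ scales $\mu$ by a constant on each $U_m$. The measures of the clopen subsets of any nonempty clopen set generate the additive group $\mathbb Z[1/2]$. Hence this constant is a power $2^{j_m}$, and
$$\sum_m2^{j_m}\mu(U_m)=1=\sum_m\mu(U_m).\tag{7.1}$$

**Germs.** The states of a generator along an infinite word are eventually trivial, unless the generator lies in $V$ and the word is $1^\infty$. So the group of germs of the stabiliser of $1^\infty$ in $G_\omega$ is $V$. At points outside the orbit of $1^\infty$, the corresponding group is trivial.

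The subgroup $K$ has the same groups of germs. To see this, we may assume that $K$ is normal and consider only $1^\infty$. Suppose $s\ne1$ satisfies $\omega_i(s)=1$ for infinitely many $i$. The interior of $\operatorname{Fix}(s)$ accumulates at $1^\infty$, so some $g\in K$ sends $1^\infty$ into that interior. Then $sgsg^{-1}\in K$ has the same germ at $1^\infty$ as $s$. At least two elements $s$ have this property, and they generate $V$. The same argument applies to $K'$.

**Recovering the tail.** Choose a point of $U_m$ in the $G_\omega$-orbit of $1^\infty$. Its image under $h$ lies in the $G_{\omega'}$-orbit of $1^\infty$. Composing $h$ with elements of the two groups gives a homeomorphism fixing $1^\infty$. Near that point, it scales $\mu$ by $2^{j_m}$ and conjugates each $s\in V$ to $\tau(s)$, for some $\tau\in\operatorname{Aut}(V)$.

On the cylinder $1^{i-1}0X^{\mathbb N}$, of measure $2^{-i}$, the element $s$ acts trivially if $\omega_i(s)=1$ and has no fixed point otherwise. Comparing the measures of fixed sets in small clopen neighbourhoods of $1^\infty$ gives
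$$2^{j_m}\sum_{\omega_i(s)=1}2^{-i}\equiv\sum_{\omega'_i(\tau s)=1}2^{-i}\pmod{\mathbb Z[1/2]}.$$
For $s\ne1$, neither binary expansion ends in an infinite string of ones. So their digits eventually agree. Thus every $j_m$ lies in
$$J=\{j\in\mathbb Z:\text{for some }\tau\in\operatorname{Aut}(V),\ \omega'_i\circ\tau=\omega_{i+j}\text{ for all large }i\}.$$

The set $J$ is a coset of the subgroup $p\mathbb Z$, with $p\ge0$, of shifts that preserve the tail of $\omega$ up to $\operatorname{Aut}(V)$. It remains to show that $0\in J$.

- If $p=0$, all the $j_m$ are equal, and (7.1) forces them to be zero.
- If $p=1$, then $J=\mathbb Z$.
- If $p\ge2$, reduce (7.1) under the ring homomorphism $\mathbb Z[1/2]\to\mathbb Z/(2^p-1)$. This gives $2^{j_1}\equiv1\pmod{2^p-1}$, so $p$ divides $j_1$.

In every case $0\in J$, which is (3). ∎

## References

[BGH] M. G. Benli, R. Grigorchuk, P. de la Harpe, *Amenable groups without finitely presented amenable covers*, Bull. Math. Sci. 3 (2013).

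[BJLPS] S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss, G. Schechtman, *Affine approximation of Lipschitz functions and nonlinear quotients*, Geom. Funct. Anal. 9 (1999).

[D] V. Dumoncel, *On the quasi-isometric classification of permutational wreath products*, arXiv preprint (2024).

[E] A. Erschler, *Not residually finite groups of intermediate growth, commensurability and non-geometricity*, J. Algebra 272 (2004).

[EFW] A. Eskin, D. Fisher, K. Whyte, *Coarse differentiation of quasi-isometries I, II*, Ann. of Math. 176 (2012) and 177 (2013).

[EZ] A. Erschler, T. Zheng, *Growth of periodic Grigorchuk groups*, Invent. Math. 219 (2020).

[G] R. Grigorchuk, *Degrees of growth of finitely generated groups and the theory of invariant means*, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

[GH] R. Grigorchuk, P. de la Harpe, *Limit behaviour of exponential growth rates for finitely generated groups*, Monogr. Enseign. Math. 38 (2001).

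[GT] A. Genevois, R. Tessera, *Asymptotic geometry of lamplighters over one-ended groups*, Invent. Math. 238 (2024).

[L] I. Lysenok, *A set of defining relations for the Grigorchuk group*, Mat. Zametki 38 (1985).

[N] V. Nekrashevych, *Self-similar groups*, Math. Surveys Monogr. 117, Amer. Math. Soc., 2005.

[R] C. Röver, *Abstract commensurators of groups acting on rooted trees*, Geom. Dedicata 94 (2002).
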